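# Hilbert spaces are exactly the universal targets for Lipschitz differentiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every Lipschitz differentiability space, every Hilbert-valued Lipschitz map is differentiable almost everywhere. This solves a problem of Caamaño, Eriksson-Bique and Soultanis. The result is sharp: there is one compact Ahlfors regular differentiability space that admits an almost nowhere differentiable Lipschitz map into each Banach space not isomorphic to a Hilbert space. For $1<p<\infty$ we also determine exactly when $L_p$-valued differentiability implies $L_r$-valued differentiability.

## 1. Introduction

Metric measure spaces $(X,d,\mu)$ are complete and separable, with $\mu$ a locally finite Borel measure. Banach spaces are real. Write $\operatorname{LIP}f$ for the Lipschitz constant of $f$, and put
$$\operatorname{Lip}f(x)=\limsup_{y\to x}\frac{\|f(y)-f(x)\|}{d(x,y)},\qquad Mf(x)=\sup_{y\ne x}\frac{\|f(y)-f(x)\|}{d(x,y)},$$
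where $y$ ranges over the domain of $f$.

A *chart* is a Borel set $U$ with a Lipschitz map $\varphi:X\to\mathbb R^\kappa$. A map $f:X\to Z$ is *differentiable* at $x\in U$ if there is a unique linear map $Df(x)$ with $\operatorname{Lip}(f-Df(x)\circ\varphi)(x)=0$. The space is a *Lipschitz differentiability space* (LDS) if almost all of it is covered by countably many charts in which every real Lipschitz function is differentiable almost everywhere. It is a *$Z$-LDS* if the same holds for Lipschitz maps into the Banach space $Z$. Up to null sets, differentiability does not depend on the choice of such charts [BW].

### Previous results

- Cheeger [Ch] proved that doubling spaces with a Poincaré inequality (PI spaces) are LDS. Cheeger and Kleiner [CK] proved that they are $Z$-LDS for every $Z$ with the Radon–Nikodym property.
- Bate–Li [BL] and Eriksson-Bique [EB] proved that a space which is a $Z$-LDS for all these $Z$ is PI rectifiable.
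- Schioppa [Sc] constructed an $\ell_2$-LDS that is not PI rectifiable. Thus differentiability depends on the target.
- For each $s>2$, Bate and Wald [BW] constructed an LDS that is a $Z$-LDS whenever $Z$ is $q$-uniformly convex with $2\le q<s$. It is not a $Z$-LDS for $Z=\ell_q$ with $q>s$, or for any non-superreflexive $Z$.
- Caamaño, Eriksson-Bique and Soultanis [CES] proved that an LDS which embeds bi-Lipschitzly into a space with the Radon–Nikodym property is rectifiable.

The introduction of [CES] ends with the following open problem.

> Is every LDS an $\ell_2$-LDS?

It is the basic case of the question, raised in [BW], of when $Y$-valued differentiability implies $Z$-valued differentiability. To my knowledge, no infinite-dimensional target was known to work for every LDS, and no $2$-uniformly convex target, such as $\ell_p$ with $1<p<2$, was known to fail.

### New results

**Theorem A.** *Every LDS is an $\ell_2$-LDS.*

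A Banach space $Z$ is *crudely finitely representable* in $W$ if all finite-dimensional subspaces of $Z$ embed linearly into $W$ with uniformly bounded distortion.

**Theorem B.** *Let $2\le q<N$ with $N$ an integer, and let $Y\ne\{0\}$ be a $q$-uniformly convex Banach space. There is a compact Ahlfors $(N+1)$-regular LDS $X$ such that, for every Banach space $Z$:*

1. *if $Z$ is crudely finitely representable in $\ell_q(Y)$, then $X$ is a $Z$-LDS;*
2. *otherwise, some Lipschitz map $X\to Z$ is differentiable almost nowhere.*

**Corollary C.**

1. *Every LDS is a $Z$-LDS if and only if $Z$ is isomorphic to a Hilbert space. A single compact Ahlfors $4$-regular LDS excludes all other $Z$.*
2. *Let $1<p<\infty$ and $1\le r<\infty$. Every $L_p$-LDS is an $L_r$-LDS if and only if $r\in\{2,p\}$ or $p\le r\le2$.*

### Method and credit

The key idea of [Sc] is that a Lipschitz map must spend Dirichlet energy to keep the two ends of a shortcut apart. Energies at different scales add by orthogonality, so almost every point sees only finitely many uncollapsed shortcuts.

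For Theorem A we show that this mechanism is necessary: every LDS satisfies an energy inequality of this kind. The proof uses sums over separated scales as in [Ba], and random signs as in Stein's maximal principle [St]. A related use of orthogonality for shortcut Laakso spaces appears in [BW], where it is credited to Eriksson-Bique. We then pass to Hilbert space by Gaussian projections. Their Lipschitz constants are uncontrolled, and a stopping time overcomes this.

For Theorem B we replace Schioppa's pair of sheets by an arbitrary finite electrical network. The ambient space is a Laakso-type space [La] with shortcuts, following [DLR] and [BW].

## 2. Preliminaries

Let $X$ be an LDS and let $F\subset X$ be closed.

**(P1)** Porous sets are null, so $d(y,F)=o(d(x,y))$ as $y\to x$, for a.e. $x\in F$. The set $F$ is an LDS with the same charts, and $\mu$ is pointwise doubling [BS, Theorem 2.4, Corollaries 2.6 and 2.7]. Consequently almost all of $X$ is covered by countably many Borel sets that are doubling metric spaces [Ba, Lemma 8.3].

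**(P2)** By (P1), a Lipschitz map $f$ satisfies $\operatorname{Lip}(f|_F)=\operatorname{Lip}f$ a.e. on $F$. Also, suppose $f=g$ on $F$ and $Mf,Mg$ are bounded on $F$. Then $\|f(y)-g(y)\|\le Cd(y,F)$, so $\operatorname{Lip}(f-g)=0$ a.e. on $F$. Extending from the closed sets $\{Mf\le k\}$ gives Stepanov's theorem: a continuous real function is differentiable a.e. on $\{Mf<\infty\}$.

**(P3)** At a.e. point $x$ of a chart, uniqueness of derivatives gives $c_x>0$ such that $\operatorname{Lip}(L\circ\varphi)(x)\ge c_x\|L\|$ for all linear $L:\mathbb R^\kappa\to Z$. At such a point, $f$ is differentiable if and only if
$$\inf_L\operatorname{Lip}(f-L\circ\varphi)(x)=0,$$
since a minimizing sequence is then Cauchy. Derivatives take values in the closed span of $f(X)$, so countably many $L$ suffice. For a jointly continuous family $f_t(x)$, with $t$ in a compact metric space, the set of pairs $(x,t)$ at which differentiability holds is therefore measurable. This justifies our uses of Fubini's theorem.

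## 3. Every LDS satisfies an energy inequality

**Proposition 3.1.** *Let $X$ be a compact LDS of positive measure with a single chart $(X,\varphi)$, and let $c>0$. There are a compact set $E\subset X$ with $\mu(E)>0$, a constant $C_0$, and a bounded nondecreasing function $\omega$ with $\omega(t)\to0$ as $t\to0$, such that every $1$-Lipschitz $h:E\to\mathbb R$ satisfies*
$$\mu\{x\in E:Mh(x)>c\}\le C_0\int_E(\operatorname{Lip}h)^2\,d\mu+\omega(\|h\|_\infty).\tag{3.1}$$

*Proof.* For Borel $A\subset X$ and $C>0$, put
$$\beta_C(A,t)=\sup_h\Big[\mu(A\cap\{Mh>c\})-C\int_X(\operatorname{Lip}h)^2\,d\mu\Big],$$
where $h:X\to\mathbb R$ ranges over $1$-Lipschitz functions with $\|h\|_\infty\le t$. This is nonnegative and nondecreasing in both $A$ and $t$. Let $\beta_C(A)$ be its limit as $t\to0$. We claim that $\beta_C(A)=0$ for some $C$ and some $A$ of positive measure. Suppose not.

*Step 1: a sequence with finite total energy.* We choose $1$-Lipschitz functions $h_i$ and radii $\rho_i$ alternately, starting with $\rho_0=1$. We require
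$$\|h_i\|_\infty\le2^{-i}\rho_{i-1}.$$
Given $h_1,\dots,h_i$, Egorov's theorem provides $0<\rho_i\le\rho_{i-1}/2$ and a set $\mathcal E_i$ with $\mu(\mathcal E_i)\le2^{-i}$ such that
$$\sum_{j\le i}\big|h_j(y)-h_j(x)-Dh_j(x)(\varphi(y)-\varphi(x))\big|\le2^{-i}d(x,y)\tag{3.2}$$
whenever $x\notin\mathcal E_i$ and $d(x,y)\le\rho_i$.

The functions are chosen in rounds. Round $l$ starts with $A=X$ and uses $C=2^l$. Choose the next $h_i$ so that the bracket defining $\beta_C$ is at least $\beta_C(A)/2$, and replace $A$ by $A\setminus\{Mh_i>c\}$. End the round once $\mu(A)\le\mu(X)/2$.

Every round ends. Otherwise the intersection $A_\infty$ of its sets has positive measure, and each of infinitely many steps removes measure at least $\beta_C(A_\infty)/2>0$.

The brackets are positive, so the functions in round $l$ have total energy at most $2^{-l}\mu(X)$. Hence
$$\sum_i\int_X(\operatorname{Lip}h_i)^2\,d\mu<\infty,$$
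while $G=\limsup_i\{Mh_i>c\}$ has measure at least $\mu(X)/2$.

*Step 2: random signs.* Let $f_\epsilon=\sum_i\epsilon_ih_i$, with independent uniform signs $\epsilon_i$. Almost every $x$ lies in only finitely many $\mathcal E_i$ and, by (P3), satisfies $\sum_i|Dh_i(x)|^2<\infty$. Fix such an $x$. The series $\sum_i\epsilon_iDh_i(x)$ converges almost surely. For large $i$ and $\rho_i<d(x,y)\le\rho_{i-1}$, we have
$$\begin{aligned}f_\epsilon(y)-f_\epsilon(x)={}&\sum_{j<i}\epsilon_jDh_j(x)(\varphi(y)-\varphi(x))\\&+\epsilon_i(h_i(y)-h_i(x))+O(2^{-i}d(x,y)).\end{aligned}\tag{3.3}$$
Here (3.2) controls the terms $j<i$, and the uniform norms control the terms $j>i$. Since $f_\epsilon$ is bounded, $Mf_\epsilon(x)<\infty$ almost surely. By Stepanov's theorem and Fubini, for a.e. $x$ the function $f_\epsilon$ is almost surely differentiable at $x$.

Take such an $x$ in $G$. For infinitely many $i$ there is $y_i$ with $|h_i(y_i)-h_i(x)|>c\,d(x,y_i)$. For large $i$, the bound on $\|h_i\|_\infty$ gives $d(x,y_i)\le\rho_{i-1}$. Since $Dh_i(x)\to0$, (3.2) gives $d(x,y_i)>\rho_i$.

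Pass to a subsequence, independent of $\epsilon$, along which
$$\frac{\varphi(y_i)-\varphi(x)}{d(x,y_i)}\quad\text{and}\quad\frac{h_i(y_i)-h_i(x)}{d(x,y_i)}$$
converge. The second limit is nonzero. If $f_\epsilon$ is differentiable at $x$, its difference quotients also converge along this subsequence. By (3.3), the signs $\epsilon_i$ then converge along the subsequence almost surely. This is absurd, and the claim follows.

*Step 3: localization.* By the claim and monotonicity, there is a compact set $E$ of positive measure with $\beta_{C_0}(E)=0$ for some $C_0$. Let $h:E\to\mathbb R$ be $1$-Lipschitz with $t=\|h\|_\infty>0$. Set $h=0$ on $\{d(\cdot,E)\ge t\}$, and extend it to a $1$-Lipschitz map $X\to[-t,t]$. By (P2), inequality (3.1) holds with
$$\omega(t)=\beta_{C_0}(E,t)+C_0\,\mu\{0<d(\cdot,E)\le t\}.\qquad\square$$

## 4. Proof of Theorem A

Until the last subsection we work on a compact LDS $E$ with one chart $\varphi:E\to\mathbb R^\kappa$. We assume that $E$ is a doubling metric space of diameter at most $1$, and that (3.1) holds with $c=2^{-9}$. The measure need not be doubling.

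### 4.1 A good-$\lambda$ inequality

Choose nested maximal $2^{-j}$-separated sets $\mathcal N_0\subset\mathcal N_1\subset\cdots$ in $E$. Let
$$w_j(x,y)=\min\{1,(3-2^jd(x,y))_+\}.$$
For a Lipschitz map $g$ into a Hilbert space, put
$$T_jg(x)=2^j\max_{y,z\in\mathcal N_j}w_j(x,y)w_j(x,z)|g(y)-g(z)|,\qquad Tg=\sup_{j\ge0}T_jg.$$
Then $Tg$ is lower semicontinuous and $Tg\le6\operatorname{LIP}g$.

For each $x$ choose $x_i\in\mathcal N_i$ with $d(x,x_i)<2^{-i}$. Telescoping along $y,x_j,x_{j+1},\dots$ gives
$$|g(y)-g(x)|\le2^{1-j}Tg(x)\qquad\text{if }y\in\mathcal N_j\text{ and }d(x,y)\le2^{1-j}.\tag{4.1}$$
If $2^{-j-1}<d(x,x')\le2^{-j}$, apply this at both $x$ and $x'$ with $y=x_j$. We obtain
$$|g(x)-g(x')|\le4d(x,x')\big(Tg(x)+Tg(x')\big).\tag{4.2}$$

**Lemma 4.1.** *There is $C_1\geq 1$ such that, for all Lipschitz $g:E\to\mathbb R$ and $\lambda>0$,*
$$\mu\{Tg>\lambda\}\le\frac{C_1}{\lambda^2}\int_E(\operatorname{Lip}g)^2\,d\mu+C_1\mu\{Tg>2\lambda\}+2\omega(\|g\|_\infty/\lambda).$$

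*Proof.* By homogeneity take $\lambda=1$. Put $t=\|g\|_\infty$ and $F=\{Tg\le2\}$. We may assume $F\ne\emptyset$. By (4.2), $g|_F$ has a $16$-Lipschitz extension $h:E\to[-t,t]$. Let $u=\min\{d(\cdot,F),t\}$.

Suppose that $x\in F$, $Tg(x)>1$ and $Mu(x)\le c$. For some $j$ there are $y,z\in\mathcal N_j$ within distance $3\cdot2^{-j}$ of $x$ such that $|g(y)-g(z)|>2^{-j}$. In particular $t>2^{-j-1}$. Since $u(y)<2^{-j-7}<t$, there is $y'\in F$ with $d(y,y')\le2^{-j-7}$. By (4.1) at $y'$ and level $j+7$,
$$|g(y)-h(y)|\le|g(y)-g(y')|+|h(y')-h(y)|\le20\cdot2^{-j-7}<2^{-j-2}.$$
The same holds for $z$. Thus $|h(y)-h(z)|>2^{-j-1}$, and so $Mh(x)>1/12$. We have proved that
$$F\cap\{Tg>1\}\subset\{Mu>c\}\cup\{M(h/16)>c\}.$$
Apply (3.1) to $u$ and $h/16$. Almost everywhere on $F$ we have $\operatorname{Lip}u=0$ and $\operatorname{Lip}h=\operatorname{Lip}g$. Off $F$, both integrands are at most $1$. $\square$

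### 4.2 Gaussian projections and a stopping time

For an $L$-Lipschitz map $H:E\to\mathbb R^m$, let $g_H=\Gamma\cdot H$, where $\Gamma$ is a standard Gaussian vector. Put
$$WH(x)=\mathbb E\,Tg_H(x).$$
The function $\xi\mapsto T(\xi\cdot H)(x)$ is a seminorm bounded by $6L|\xi|$. Gaussian concentration for Lipschitz functions [Le] therefore gives
$$\mathbb P\big(|Tg_H(x)-WH(x)|\ge u\big)\le2e^{-u^2/(72L^2)}.\tag{4.3}$$
Where $H$ is differentiable, the seminorm $\xi\mapsto\operatorname{Lip}(\xi\cdot H)(x)$ is bounded by $L|\xi|$ and vanishes on a subspace of codimension at most $\kappa$. Hence
$$\mathbb E(\operatorname{Lip}g_H(x))^2\le\kappa L^2\quad\text{for a.e. }x.\tag{4.4}$$

**Lemma 4.2.** *There is $L_0$, depending only on the doubling constant of $E$, with the following property. For every $1$-Lipschitz $H:E\to\mathbb R^m$ and $\lambda>0$, there is an $L_0$-Lipschitz map $\widetilde H$ from $E$ into the convex hull of $H(E)$ such that:*

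- (a) *$\widetilde H=H$ on the closed set $\{WH\le\lambda\}$;*
- (b) *$W\widetilde H>\lambda$ on $\{WH>\lambda\}$;*
- (c) *$W\widetilde H\le\lambda+L_0$ on $E$.*

*Proof.* Constants $C$ in this proof depend only on the doubling constant.

*The stopping scale.* Put $m_k(x)=\mathbb E\max_{j\le k}T_jg_H(x)$, so that $m_k\uparrow WH$. At most $C$ pairs $(y,z)$ contribute to $T_jg_H(x)$. For each, $2^j(g_H(y)-g_H(z))$ has standard deviation at most $6$, and the weight is $2^{j+1}$-Lipschitz in $x$. Thus
$$\mathbb E\,T_jg_H(x)\le C,\qquad\mathbb E|T_jg_H(x)-T_jg_H(x')|\le C2^jd(x,x').$$
It follows that
$$m_0\le C,\qquad m_{k+1}\le m_k+C,\qquad|m_k(x)-m_k(x')|\le C2^kd(x,x').\tag{4.5}$$

Let $k(x)$ be the first $k$ with $m_k(x)>\lambda$, or $\infty$ if there is none. Define
$$\rho(x)=\tfrac1{100}\inf_{x'\in E}\big(2^{-k(x')}+d(x,x')\big),\qquad S=\{\rho=0\}\cup\bigcup_j\{y\in\mathcal N_j:\rho(y)\le2^{-j}\}.$$
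The function $\rho$ is $\frac1{100}$-Lipschitz, and $\rho(x)\le2^{-k(x)}/100$. We record three facts.

(i) If $\rho(x)\le2^{-j-1}$, then every $y\in\mathcal N_j$ with $w_j(x,y)>0$ belongs to $S$. Indeed, $\rho(y)\le2^{-j-1}+\frac3{100}2^{-j}$.

(ii) If $\rho(x)\le2^{-k-1}$, then $m_k(x)\le\lambda+C$. Indeed, some $x'$ satisfies $2^{-k(x')}+d(x,x')\le2^{6-k}$. Then $k\le k(x')+6$, and (4.5) applies.

(iii) If $\rho(x)>0$, then $S\cap B(x,50\rho(x))$ has at most $C$ points. Indeed, $\rho\ge\rho(x)/2$ on this ball. Since the nets are nested, these points are $\rho(x)/2$-separated.

By (iii), $S$ is closed. By (i), $\delta(x):=d(x,S)\le4\rho(x)$.

*The extension.* We use a Whitney extension. Put $\widetilde H=H$ on $S$. For $x\notin S$, put
$$\widetilde H(x)=\sum_{s\in S}\phi_s(x)H(s),\qquad\phi_s=\frac{\psi_s}{\sum_{s'}\psi_{s'}},\qquad\psi_s(x)=(2\delta(x)-d(x,s))_+.$$
At most $C$ terms are nonzero, each $\psi_s$ is $3$-Lipschitz, and $\sum_s\psi_s(x)\ge\delta(x)$. Also $|\widetilde H-H|\le2\delta$.

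If $d(x,y)\ge\delta(x)/2$, the last bound gives $|\widetilde H(x)-\widetilde H(y)|\le11d(x,y)$. Otherwise $\sum_s|\phi_s(x)-\phi_s(y)|\le Cd(x,y)/\delta(x)$, and only points $s$ within $4\delta(x)$ of $x$ occur. Then
$$|\widetilde H(x)-\widetilde H(y)|=\Big|\sum_s(\phi_s(x)-\phi_s(y))(H(s)-H(x))\Big|\le Cd(x,y).$$
So $\widetilde H$ is $C$-Lipschitz.

*The three properties.* Property (a) holds because $\rho=0$ on $\{WH\le\lambda\}$. By (i),
$$T_jg_{\widetilde H}(x)=T_jg_H(x)\quad\text{whenever }\rho(x)\le2^{-j-1}.$$
This covers all $j\le k(x)$ and proves (b). With (ii), it also proves (c) when $\rho(x)=0$.

Suppose $\rho(x)>0$, and let $k$ be the largest integer with $\rho(x)\le2^{-k-1}$. By (ii), the levels $j\le k$ contribute at most $\lambda+C$ to $W\widetilde H(x)$. The levels $j>k$ involve only points of $B(x,6\rho(x))$. On that ball, $\widetilde H$ takes values in the span of $H(S\cap B(x,50\rho(x)))$, which has dimension at most $C$. If $P$ is the orthogonal projection onto this span, then
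$$\mathbb E\sup_{j>k}T_jg_{\widetilde H}(x)\le6\operatorname{LIP}(\widetilde H)\,\mathbb E|P\Gamma|\le C.$$
This proves (c). $\square$

**Proposition 4.3.** *Let $H_n$ be $1$-Lipschitz maps from $E$ into Euclidean spaces of arbitrary finite dimensions. Suppose that*
$$\|H_n\|_\infty\to0\qquad\text{and}\qquad\mathbb E\int_E(\operatorname{Lip}g_{H_n})^2\,d\mu\to0.$$
*Then $TH_n\to0$ in measure.*

*Proof.* Write $g_n=g_{H_n}$. Doubling gives $|\mathcal N_j|\le C^{j+1}$. Chaining along the nets, with the usual bound on a finite Gaussian maximum, gives for every $k$
$$\mathbb E\|g_n\|_\infty\le|\mathcal N_k|\,\|H_n\|_\infty+C\sum_{j>k}2^{-j}\sqrt j.$$
Thus $\mathbb E\|g_n\|_\infty\to0$, and $\mathbb E\,\omega(\|g_n\|_\infty/\lambda)\to0$ for each $\lambda>0$.

Define $a(\lambda)=\limsup_n\mathbb E\,\mu\{Tg_n>\lambda\}$. Lemma 4.1 gives
$$a(\lambda)\le C_1a(2\lambda)\qquad(\lambda>0).\tag{4.6}$$

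We now show that $a$ has Gaussian decay. Fix a large $\lambda$ and put $U_n=\{WH_n>\lambda\}$. Let $\widetilde H_n$ be given by Lemma 4.2, and put $\tilde g_n=g_{\widetilde H_n}$. Then $\|\tilde g_n\|_\infty\le\|g_n\|_\infty$. Two applications of Lemma 4.1 give
$$\mathbb E\,\mu\{T\tilde g_n>\lambda/2\}\le\frac C{\lambda^2}\,\mathbb E\int_E(\operatorname{Lip}\tilde g_n)^2\,d\mu+C\,\mathbb E\,\mu\{T\tilde g_n>2\lambda\}+o(1)$$
as $n\to\infty$. Here and below, the constants $C$ and $\gamma>0$ are independent of $n$ and $\lambda$.

By (b) and (4.3), the left side is at least $\mu(U_n)/2$. By (a), (P2) and (4.4), the expected energy is at most $\kappa L_0^2\mu(U_n)+o(1)$. By (c) and (4.3), the last expectation is at most $Ce^{-\gamma\lambda^2}$. Hence
$$\tfrac12\mu(U_n)\le C\kappa L_0^2\lambda^{-2}\mu(U_n)+Ce^{-\gamma\lambda^2}+o(1).$$
For large $\lambda$, the first term on the right can be absorbed. Thus $\limsup_n\mu(U_n)\le Ce^{-\gamma\lambda^2}$. Applying (4.3) to $H_n$ outside $U_n$, we get
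$$a(2\lambda)\le Ce^{-\gamma\lambda^2}+2\mu(E)e^{-\lambda^2/72}$$
for all large $\lambda$. By (4.6), $a(\lambda)\le C_1^ka(2^k\lambda)\to0$ as $k\to\infty$. So $a(\lambda)=0$ for every $\lambda>0$.

Finally, if $TH_n(x)>\lambda$, a single term in the definition of $T$ exceeds $\lambda$. The corresponding Gaussian variable has standard deviation greater than $\lambda$, so $\mathbb P(Tg_n(x)>\lambda)\ge1/4$. Therefore $\limsup_n\mu\{TH_n>\lambda\}\le4a(\lambda)=0$. $\square$

### 4.3 Conclusion

Suppose a $1$-Lipschitz map $f=(f_i):X\to\ell_2$ on an LDS is nondifferentiable on a set of positive measure. By (P1), that set contains a compact doubling set of positive measure and diameter at most $1$, lying in one chart. Proposition 3.1 gives a further subset $E$ of positive measure satisfying the assumptions of this section.

Apply (4.4) and (P3) to $(f_1,\dots,f_m)$ and let $m\to\infty$. This gives
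$$c_x^2\sum_i|Df_i(x)|^2\le\kappa\quad\text{for a.e. }x\in E.$$

Let $R_n=(f_i)_{i>n}$. By compactness, $R_n\to0$ uniformly on $E$. The functions $TR_n$, computed on $E$, decrease with $n$. We claim that their limit is zero almost everywhere.

Otherwise there are $\lambda,\delta>0$ with $\mu\{TR_n>\lambda\}>\delta$ for all $n$. By monotone convergence, some finite truncation $H_n$ of $R_n$ satisfies $\mu\{TH_n>\lambda\}>\delta$. But, almost everywhere on $E$,
$$\mathbb E(\operatorname{Lip}g_{H_n}(x))^2\le\min\Big\{\kappa,\ (\operatorname{LIP}\varphi)^2\sum_{i>n}|Df_i(x)|^2\Big\}\longrightarrow0.$$
Dominated convergence and Proposition 4.3 give a contradiction.

By Egorov's theorem, $TR_n\to0$ uniformly on a compact set $E'\subset E$ of positive measure. By (4.2), $\operatorname{LIP}(R_n|_{E'})\to0$. By (P2), $\operatorname{Lip}R_n(x)\to0$ for a.e. $x\in E'$, with $\operatorname{Lip}$ now computed in $X$. Each $(f_1,\dots,f_n)$ is differentiable almost everywhere. So (P3) shows that $f$ is differentiable a.e. on $E'$. This contradiction proves Theorem A. $\square$

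## 5. Networks

Fix $Y,q,N$ as in Theorem B. Call $Z$ *good* if it is crudely finitely representable in $\ell_q(Y)$. Since $\ell_q(Y)$ is uniformly convex, good spaces are reflexive. In particular, Rademacher's theorem holds for them.

Pisier [Pi] proved that martingales with values in a $q$-uniformly convex space satisfy
$$\sum_k\|\xi_{k+1}-\xi_k\|_{L^q}^q\le C\sup_k\|\xi_k\|_{L^q}^q.\tag{5.1}$$
This passes from $Y$ to $\ell_q(Y)$ by summation. It then passes to every good $Z$ by approximation with simple martingales.

A *network* consists of a vertex set $V=\{0,1\}^m$ and finitely many edges, with parallel edges allowed. The edges are divided into a nonempty set $\mathcal D$ of *detectors* and a set $\mathcal R$ of *resistors*. Each edge $e$ has distinct endpoints $e^\pm$ and an integer length $\lambda_e\ge1$. Write $\partial_eh=h(e^+)-h(e^-)$. The network is *admissible* if
$$\sum_{e\in\mathcal D}\lambda_e^{N-q}\|\partial_eh\|^q\le\sum_{e\in\mathcal R}\lambda_e^{N-q}\|\partial_eh\|^q\quad\text{for all }h:V\to Y.\tag{5.2}$$
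For example, one detector parallel to one resistor of the same length is admissible. If $Z$ is good, then (5.2) also holds for $h:V\to Z$, up to a factor independent of the admissible network.

**Lemma 5.1.** *If $Z$ is not good and $\delta>0$, there are an admissible network and a map $\Phi:V\to Z$ such that*
$$\lambda_e/2\le\|\partial_e\Phi\|\le\lambda_e\quad\text{for all }e,\qquad\sum_{e\in\mathcal R}\lambda_e^N\le\delta\sum_{e\in\mathcal D}\lambda_e^N.$$

*Proof.* For every $L>1$, some finite set $P\subset Z$ has no embedding into $\ell_q(Y)$ with distortion at most $L$. Otherwise $Z$ embeds with distortion $L$ into an ultrapower of $\ell_q(Y)$. This ultrapower is reflexive and finitely representable in $\ell_q(Y)$. Differentiating the embedding on each finite-dimensional subspace would then show that $Z$ is good.

Rescale $P$ so that its nonzero distances are at least $1$. We use the separation argument of [LLR]. The vectors $(\|h(u)-h(v)\|^q)_{u\ne v}$, for $h:P\to\ell_q(Y)$, form a convex cone. It misses the open box
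$$\|u-v\|^q<t_{uv}<L^q\|u-v\|^q.$$
The positive and negative parts of a separating functional give weights $\alpha,\beta\ge0$, not both zero, such that
$$\sum\alpha_{uv}\|h(u)-h(v)\|^q\le\sum\beta_{uv}\|h(u)-h(v)\|^q\quad\text{for all }h,$$
$$\sum\alpha_{uv}\|u-v\|^q\ge L^q\sum\beta_{uv}\|u-v\|^q.$$
In particular $\alpha\ne0$.

Put $\lambda_{uv}=\lceil\|u-v\|\rceil$. Decrease $\alpha$ and increase $\beta$, by factors of at most $2$, so that all $\alpha_{uv}\lambda_{uv}^{q-N}$ and $\beta_{uv}\lambda_{uv}^{q-N}$ are rational. Clear denominators. Use the resulting integers as the numbers of detectors and resistors, respectively, of length $\lambda_{uv}$ between $u$ and $v$. Then (5.2) holds, and
$$\sum_{\mathcal R}\lambda_e^N\le2^{q+2}L^{-q}\sum_{\mathcal D}\lambda_e^N.$$
Take $L$ large and let $\Phi$ be the inclusion. Add isolated vertices, mapped to $0$, until the number of vertices is a power of $2$. $\square$

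### Placing a network in a cube

Let $Q=[0,1]^N$ and $\Pi=\{x\in Q:x_N=1/2\}$. For $j\ge1$, let $\Lambda_j$ be the set of points of $Q$ whose coordinates are all odd multiples of $2^{-j}$. Cubes are closed and parallel to the axes.

For each admissible network, fix an integer $a\ge1$ and an $(N-1)$-dimensional cube $U_e\subset\Pi$ for each edge. Choose these cubes at distance at least $2^{-a}$ from each other, from $\partial Q$, and from the centre of $Q$. Put $\Lambda=\Lambda_{a+1}\cup\dots\cup\Lambda_{a+m}$. Its distance from $\Pi\cup\partial Q$ is at least $2^{-a-m}$.

A *block* is an admissible network together with an integer $\nu\ge1$. There are countably many blocks. For each one, fix the following data, in this order.

- For each edge $e$, choose $\nu$ distinct points with dyadic rational coordinates in the relative interior of $U_e$.
- Choose $0<\theta\le2^{-a-m}/\nu$ so that the cubes of side $\theta$ centred at these points are disjoint, lie in the interior of $Q$, and meet $\Pi$ inside the corresponding $U_e$.
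- Choose a power of two $r$ so small that $s_e:=r\lambda_e$ satisfies $5s_e\le\theta$ and $s_e^{N-q}\le\theta^N$ for all $e$.

Let $\mathcal K_e$ be the family of $\nu$ cubes of side $s_e$ centred at the points chosen for $e$. The next lemma replaces the energy lower bound of [Sc].

**Lemma 5.2.** *Let $Z$ be good, and let $h_v:Q\to Z$, $v\in V$, be Lipschitz. Suppose that $h_{e^+}=h_{e^-}$ on $K\cap\Pi$ for all $e\in\mathcal R$ and $K\in\mathcal K_e$. Then*
$$\sum_{e\in\mathcal D}\sum_{K\in\mathcal K_e}s_e^{-q}\int_K\|h_{e^+}-h_{e^-}\|^q\le C\sum_{v\in V}\int_Q\|\nabla h_v\|^q,$$
*with $C$ independent of the block.*

*Proof.* Write $\langle h\rangle_J$ for the mean over a cube $J$. Testing against functionals shows that the classical estimate
$$\|h(x)-\langle h\rangle_J\|\le C\int_J\|\nabla h(y)\|\,|x-y|^{1-N}\,dy$$
holds for $Z$-valued maps. Hence so do the Poincaré, Sobolev and Morrey inequalities.

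For $K\in\mathcal K_e$, let $\widehat K$ be the concentric cube of side $\theta$. Hölder's and Sobolev's inequalities give
$$s_e^{-q}\int_K\|h-\langle h\rangle_{\widehat K}\|^q\le\|h-\langle h\rangle_{\widehat K}\|_{L^{Nq/(N-q)}(\widehat K)}^q\le C\int_{\widehat K}\|\nabla h\|^q.$$
Since $s_e^{N-q}\le|\widehat K|$, we also have
$$s_e^{N-q}\|\langle h\rangle_{\widehat K}-\langle h\rangle_Q\|^q\le\int_{\widehat K}\|h-\langle h\rangle_Q\|^q.$$
Sum over the disjoint cubes $\widehat K$ and apply Poincaré's inequality on $Q$:
$$\sum_e\sum_{K\in\mathcal K_e}s_e^{-q}\int_K\|h-\langle h\rangle_Q\|^q\le C\int_Q\|\nabla h\|^q.\tag{5.3}$$

Put $\bar h(v)=\langle h_v\rangle_Q$ and $\mathcal E=\sum_v\int_Q\|\nabla h_v\|^q$. On a resistor cube, integration from $\Pi$ in the last coordinate gives
$$s_e^{-q}\int_K\|h_{e^+}-h_{e^-}\|^q\le\int_K\|\nabla h_{e^+}-\nabla h_{e^-}\|^q.$$
Together with (5.3) for each $h_v$, this yields $\nu\sum_{\mathcal R}s_e^{N-q}\|\partial_e\bar h\|^q\le C\mathcal E$. By (5.2), the corresponding sum over $\mathcal D$ is also at most $C\mathcal E$. A second application of (5.3) finishes the proof. $\square$

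## 6. Proof of Theorem B

### 6.1 The space

List the blocks in a sequence in which each occurs infinitely often. Denote the data at stage $k$ by $a_k,m_k,r_k$. Starting with $n_1=0$, place a rescaled copy of the $k$-th block in every dyadic cube of side $2^{-n_k}$ in $Q$. Its cubes have sides
$$s_{k,e}=\sigma_k\lambda_e,\qquad\text{where }\sigma_k=2^{-n_k}r_k.$$
Choose $n_{k+1}$ so large that their vertices lie in $2^{-n_{k+1}}\mathbb Z^N$ and
$$2^{-n_{k+1}}\le2^{-k}\sigma_k.\tag{6.1}$$
Put $I_k=\{n_k+a_k+1,\dots,n_k+a_k+m_k\}$. Then $I_k\subset(n_k,n_{k+1}]$ and $s_{k,e}\le2^{-\max I_k}$.

Let $\Omega=\{0,1\}^{\mathbb N}$, and let $[z]_n$ be the set of sequences with the same first $n$ bits as $z$. Regard $v_k(z)=z|_{I_k}$ as a vertex of the $k$-th network.

A *gate* has a support $S\subset Q$, an involution $\tau$ of $\Omega$, a cost and a level. There are two kinds.

- For each $j\ge1$, there is a gate with support $\Lambda_j$, cost $0$ and level $j$. It flips bit $j$.
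- For each edge $e$ at stage $k$, there is a gate of level $\min I_k$, supported on all copies of the sets $K\cap\Pi$ with $K\in\mathcal K_e$. Its involution $\tau_{k,e}$ interchanges the values $e^-$ and $e^+$ of $v_k(z)$ and changes nothing else. Its cost is $0$ for a resistor and $s_{k,e}$ for a detector.

*Distinct gates of level at most $n$ have supports at distance at least $2^{-n}$.* Indeed, on these supports the last coordinate is an odd multiple of $2^{-j}$ or of $2^{-n_k-1}$, respectively. This settles the case of different exponents. The case of equal exponents follows from the choice of the $U_e$.

Allow three kinds of moves in $Q\times\Omega$:

- horizontal moves $(x,z)\to(x',z)$, at cost $|x-x'|$;
- vertical moves $(x,z)\to(x,z')$ with $z'\in[z]_n$, at cost $2^{-n}$, for any $n\ge0$;
- gate moves $(x,z)\to(x,\tau z)$ with $x\in S$, at the cost of the gate.

Let $d$ be the infimum of the total costs of finite chains of moves. Let $X$ be the associated metric quotient. It is a continuous image of $Q\times\Omega$, hence compact. Let $\mu$ be the image of the product of Lebesgue measure and the fair coin measure. The map $\varphi(x,z)=x$ is $1$-Lipschitz and is an isometry on each sheet $Q\times\{z\}$. So derivatives with respect to $\varphi$ are unique.

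The quotient map is injective over the full-measure set of $x$ lying in no gate support. Indeed, to change bit $j$, a chain must make a vertical move of cost at least $2^{1-j}$, or visit one of finitely many compact supports. We therefore identify $X$ and $Q\times\Omega$ as measure spaces.

An *$n$-box* is a set $J\times[z]_n$, where $J\subset Q$ is a cube of side $2^{-n}$. It has measure $2^{-n(N+1)}$ and diameter at most $C2^{-n}$.

**Lemma 6.1.** *Let $p=(x,z)$, and let $J\subset Q$ be a cube of side $2^{-n}$ containing $Q\cap B(x,2^{-n-1})$. The open ball $B(p,2^{-n-1})$ lies in the union of $J\times[z]_n$ and at most one other $n$-box over $J$. If the second box is needed, the two boxes are joined by a gate move of cost less than $2^{-n}$.*

*Proof.* A chain from $p$ of cost less than $2^{-n-1}$ stays over $B(x,2^{-n-1})$. Its vertical moves and its gates of level greater than $n$ preserve the first $n$ bits. At most one gate of level at most $n$ has support meeting $B(x,2^{-n-1})$. Whenever this gate changes the first $n$ bits, it either flips one fixed bit or interchanges the restrictions of $e^-$ and $e^+$ to $I_k\cap[1,n]$. So at most two strings of first $n$ bits can be reached. The first move that changes the string joins the two boxes. $\square$

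It follows that $\mu$ is Ahlfors $(N+1)$-regular. In particular, the Lebesgue differentiation theorem holds.

For good $Z$ and Lipschitz $u:X\to Z$, let $\nabla u$ be the derivative in $x$. It exists almost everywhere.

**Lemma 6.2.** *Let $Z$ be good and $u:X\to Z$ Lipschitz. For every $\varepsilon>0$ there is $\delta>0$ such that, on any $n$-box where the mean of $\|\nabla u\|$ is at most $\delta$, the oscillation of $u$ is at most $\varepsilon2^{-n}$.*

*Proof.* We may assume that $u$ is $1$-Lipschitz. Averaging over the bits after $n+l$ changes $u$ by at most $2^{-n-l}$. On the box, this produces $2^l$ functions on $J$. Each is $1$-Lipschitz, with mean gradient norm at most $2^l\delta$. By Morrey's inequality, each has oscillation at most $C2^{-n}(2^l\delta)^{1/(N+1)}$.

Two of these functions whose labels differ only in bit $j$ agree on $\Lambda_j\cap J$. This set is nonempty for $j>n$. So the oscillation of $u$ on the box is at most
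$$2^{-n}\big(2^{1-l}+C(l+1)(2^l\delta)^{1/(N+1)}\big).$$
Choose $l$ large and then $\delta$ small. $\square$

### 6.2 Differentiability for good targets

Let $Z$ be good and $f:X\to Z$ be $1$-Lipschitz. Let $A_k$ be the set of $(x,z)$ such that $x$ lies in a stage-$k$ cube of a detector $e$ and $v_k(z)=e^-$. Define
$$\eta_k(x,z)=\frac{\|f(x,z)-f(x,\tau_{k,e}z)\|}{s_{k,e}}\quad\text{on }A_k,\qquad\eta_k=0\quad\text{elsewhere.}$$

Let $f_n$ be the average of $f$ over the bits after $n$, and let $\Delta_k=f_{n_{k+1}}-f_{n_k}$. The function $f_{n_k}$ does not depend on the bits in $I_k$. Since resistor gates have cost zero, $\Delta_k$ agrees at the two ends of each stage-$k$ resistor move.

Freeze the bits outside $I_k$, apply the scale-invariant Lemma 5.2 to $\Delta_k$ in each dyadic cube of side $2^{-n_k}$, and integrate. Since $\|f-f_{n_{k+1}}\|_\infty\le2^{-k}\sigma_k$, we obtain
$$\|\eta_k\|_{L^q}\le C\|\nabla\Delta_k\|_{L^q}+2^{1-k}.$$
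The sequence $\nabla f_{n_k}$ is a bounded martingale. By (5.1), $\sum_k\|\eta_k\|_{L^q}^q<\infty$. Thus the functions $G_l=\sum_{k\ge l}\eta_k^q$ are integrable and tend to zero almost everywhere.

Let $p$ be a Lebesgue point of $\nabla f$ and of every $G_l$, with $G_l(p)\to0$. Almost every point has these properties. Put $u=f-\nabla f(p)\circ\varphi$. The boxes in Lemma 6.1 lie in $B(p,C2^{-n})$ and have comparable measure. By Lemma 6.2, the oscillation of $u$ on each is $o(2^{-n})$.

To prove $\operatorname{Lip}u(p)=0$, it remains to show that the connecting moves $(y,w)\to(y,\tau w)$ satisfy
$$\|f(y,w)-f(y,\tau w)\|=o(2^{-n}).$$
Suppose instead that the left side is at least $\varepsilon2^{-n}$ for infinitely many $n$. For each such $n$, the gate is a detector $e$ of some stage $k$, with
$$\varepsilon2^{-n}\le s_{k,e}\le2^{-n}.$$
In particular $k\to\infty$ as $n\to\infty$. Interchanging $w$ and $\tau w$ if necessary, assume $v_k(w)=e^-$. Let $K$ be the stage-$k$ cube containing $y$.

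Let $j$ be least with $2^{-j}\le\varepsilon2^{-n}/8$. Then $j\ge\max I_k$, so $\tau$ maps $[w]_j$ onto $[\tau w]_j$. The Lipschitz condition gives $\eta_k\ge\varepsilon/2$ on
$$\big(K\cap B(y,\varepsilon2^{-n}/8)\big)\times[w]_j.$$
This set lies in $B(p,C2^{-n})$ and has measure at least $c(\varepsilon2^{-n})^{N+1}$. Letting $n\to\infty$ gives $G_l(p)\ge c\varepsilon^{N+1+q}$ for every $l$, a contradiction.

This proves part (1). Taking $Z=\mathbb R$ shows that $X$ is an LDS.

### 6.3 Nondifferentiability for all other targets

Suppose $Z$ is not good.

*One stage.* Given $\delta>0$, take a network and $\Phi$ from Lemma 5.1. Put $b=\max\{1,\max_v\|\Phi(v)\|\}$. Consider a block with this network and $\nu\ge b$. Then $rb\le2^{-a-m}/5$. On $Q$, define
$$\psi(x)=\min\Big\{1,\frac{\operatorname{dist}(x,\Lambda)}{rb}\Big\},\qquad\chi_K(x)=\Big(1-\frac{\operatorname{dist}(x,K)}{s_e}\Big)_+\quad(K\in\mathcal K_e),$$
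$$\Psi(x,v)=r\psi(x)\Big(\Phi(v)+\sum_{e\in\mathcal R,\ e^-=v}\ \sum_{K\in\mathcal K_e}\chi_K(x)\,\partial_e\Phi\Big).$$
The functions $\chi_K$ are supported in the disjoint cubes $3K$. Therefore:

- $\|\Psi\|\le rb$, and each $\Psi(\cdot,v)$ is $2$-Lipschitz;
- $\Psi(\cdot,v)=0$ on $\Lambda$;
- $\Psi(\cdot,e^-)=\Psi(\cdot,e^+)$ on the cubes of each resistor $e$;
- $\Psi(\cdot,v)=r\Phi(v)$ on $\partial Q$ and on all detector cubes.

Extend $\Psi$ periodically in $x$. If this block occurs at stage $k$, put
$$F_k(x,z)=2^{-n_k}\Psi(2^{n_k}x,v_k(z)).$$
Then $F_k$ is $2$-Lipschitz on $X$, as we check move by move. The listed properties handle horizontal moves and the gates that change bits in $I_k$. Other gates leave $F_k$ unchanged. A vertical move changing a bit in $I_k$ costs more than $2^{-\max I_k}\ge2\|F_k\|_\infty$.

Let $B_k$ consist of the points $(x,z)$ satisfying either of these conditions:

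- $x$ is within $2b\sigma_k$ of $\bigcup_{j\in I_k}\Lambda_j$;
- $x\in5K$ for a stage-$k$ cube $K$ of a resistor $e$, and $v_k(z)\in\{e^-,e^+\}$.

A chain of cost less than $\sigma_k$ starting outside $B_k$ cannot change $v_k$. Indeed, the relevant gates of cost zero are too far away, and the other relevant moves cost at least $\sigma_k$. Along such a chain, $F_k=\sigma_k\Phi(v_k(z))$. Hence
$$F_k\text{ is constant on }B(p,\sigma_k)\quad\text{for }p\notin B_k.\tag{6.2}$$

We have $\mu(A_k)=2^{-m}\nu r^N\sum_{\mathcal D}\lambda_e^N$, and
$$\mu(B_k)\le C|\Lambda|(rb)^N+C2^{-m}\nu r^N\sum_{\mathcal R}\lambda_e^N\le C\Big(\frac{2^m|\Lambda|b^N}{\nu}+\delta\Big)\mu(A_k),$$
with $C=C(N)$. Choosing $\delta$ small and then $\nu$ large makes $\mu(B_k)/\mu(A_k)$ as small as we wish.

*Summing stages.* Fix $\varepsilon\in(0,1)$. For each $i\ge1$, choose a block and $\Phi$ for which this ratio is at most $\varepsilon2^{-i-1}$. The measure $\mu(A_k)$ depends only on the block. Select $\lceil1/\mu(A_k)\rceil$ previously unused stages at which this block occurs. Over all selected stages,
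$$\sum_k\mu(A_k)=\infty,\qquad\sum_k\mu(B_k)\le\varepsilon.$$
Up to a null set, $A_k$ depends only on the bits of $z$ in $I_k$ and the binary digits of $x$ in positions $(n_k,n_{k+1}]$. These events are independent. By Borel–Cantelli, almost every point belongs to infinitely many selected $A_k$.

Let $F=\sum_kF_k$, summed over the selected stages. By (6.1), $\sum_{k'>k}\|F_{k'}\|_\infty\le\sigma_k$, so $F$ is continuous.

If $p=(x,z)\in A_k$ with $k$ selected, put $p'=(x,\tau_{k,e}z)$. Only the summand $F_k$ distinguishes these points, and
$$\varphi(p')=\varphi(p),\qquad d(p,p')\le2s_{k,e},\qquad\|F(p')-F(p)\|\ge s_{k,e}/2.$$
Thus $F$ is differentiable almost nowhere.

Now let $p$ lie in no selected $B_k$, and let $t=d(p,p')>0$ for an arbitrary $p'$. Take the first selected $k$ with $\sigma_k\le t$. By (6.2), the earlier summands agree at $p$ and $p'$. Therefore
$$\|F(p')-F(p)\|\le2t+2\sigma_k\le4t.$$
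So the closed set $P=\{MF\le4\}$ has measure at least $1-\varepsilon$.

Banach-valued Lipschitz maps on a doubling subset of a metric space have Lipschitz extensions [LN, Theorem 1.6]. Extend $F|_P$ to $X$. By (P2), the extension is nondifferentiable at almost every point of $P$.

*Full measure.* Let $\widehat F_i$ be this extension for $\varepsilon=2^{-i}$, rescaled so that its uniform norm and Lipschitz constant are at most $2^{-i}$. Consider $\sum_it_i\widehat F_i$ with independent uniform $t_i\in[0,1]$. At almost every $p$, some $\widehat F_i$ is nondifferentiable. With the other coefficients fixed, at most one value of $t_i$ makes the sum differentiable at $p$. By Fubini, almost every such sum is a Lipschitz map that is differentiable almost nowhere. This proves Theorem B. $\square$

## 7. Proof of Corollary C

(1) Lipschitz maps on a separable space have separable range, so Theorem A gives sufficiency. For necessity, use Theorem B with $Y=\mathbb R$, $q=2$ and $N=3$. A space crudely finitely representable in $\ell_2$ embeds linearly into an ultrapower of $\ell_2$, and so is isomorphic to a Hilbert space.

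(2) The case $r=2$ is Theorem A, and $r=p$ is trivial. If $p\le r\le2$, then $L_r$ embeds linearly and isometrically into $L_p$ [AK], which gives the implication.

Conversely, suppose every $L_p$-LDS is an $L_r$-LDS. Theorem B, with $Y=L_p$ and $q=\max\{2,p\}$, shows that $L_r$ is crudely finitely representable in $\ell_q(L_p)$.

If $p\le2$, this space has type $p$ and cotype $2$, which forces $p\le r\le2$. If $p>2$, it is an $L_p$-space, and taking ultrapowers shows that $\ell_r$ embeds linearly into $L_p$. By the Kadec–Pełczyński theorem [AK], every infinite-dimensional closed subspace of $L_p$ is isomorphic to $\ell_2$ or contains $\ell_p$. Hence $r\in\{2,p\}$. $\square$
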